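\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Invariant subspaces for dissipative operators\\ with compact imaginary part}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}

\medskip

We prove that a bounded operator in a complex Hilbert space has a non-trivial invariant subspace, and is even triangularizable, if its imaginary part is compact and has nuclear negative part. In particular this holds for every dissipative operator with compact imaginary part, however slowly the eigenvalues of the imaginary part decay. The main step is to show that an invertible contraction $T$ with compact $I-T^*T$ shares a non-trivial invariant subspace with its inverse.

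\section{Introduction}

Let $T$ be a bounded operator in a complex Hilbert space, and suppose that $\im T=(T-T^*)/2i$ is compact. Whether $T$ must have a (closed, non-trivial) invariant subspace is a question that goes back to the 1950s. The classical positive answers require some rate of decay of the singular numbers $s_n$ of $\im T$. Livshits \cite{Liv} treated the nuclear case and Sahnovich \cite{Sah} the Hilbert--Schmidt case. Gohberg and Krein, Macaev, and Schwartz covered all Schatten classes (see \cite{GK,Sch}), and Macaev \cite{Mac} reached the condition $\sum s_n/n<\infty$.

The results that need no rate of decay concern real scalars. Lomonosov \cite{Lom92} found an invariant real-linear subspace. Simoni\v{c} \cite{Sim} solved the problem in real Hilbert spaces, and Lomonosov and Shulman \cite{LS} extended this to commutative families. The last two results combine a variational argument with the following theorem of Lomonosov \cite{Lom91}, which we quote for a Hilbert space $H$. We write $\la x,y\ra$ for the value of a functional $y\in H^*$ at $x\in H$, and $\|\cdot\|_e$ for the essential norm.

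\begin{theorem}\label{Lom}
If an algebra $\mathcal A\subset\mathcal B(H)$ is not dense in the weak operator topology, then there are non-zero $x\in H$, $y\in H^*$ with $|\la Ax,y\ra|\le\|A\|_e$ for all $A\in\mathcal A$.
\end{theorem}

The general invariant subspace problem in Hilbert space was recently answered in the negative \cite{Cl}; see also \cite{Ba}. So a positive answer to our question has to use the special structure of $T$. Here we obtain one, over the complex field and with no rate of decay, for dissipative operators ($\im T\ge0$) and their nuclear perturbations. For a selfadjoint $K$ we denote by $K_+$ and $K_-$ its positive and negative parts, so that $K=K_+-K_-$.

\begin{theorem}\label{main}
Let $T$ be a bounded operator in a complex Hilbert space $H$, $\dim H>1$. If $\im T$ is compact and $(\im T)_-$ is nuclear, then $T$ has a non-trivial invariant subspace. Moreover, $T$ is triangularizable: some maximal chain of subspaces of $H$ consists of invariant subspaces of $T$.
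\end{theorem}

Passing to $-T$ one can interchange the two signs. We do not settle the case in which both parts of $\im T$ are arbitrary compact operators. The theorem contains the existence theorem of Livshits, but not that of Macaev.

The Cayley transform of a bounded dissipative operator is a contraction whose spectrum omits an arc of the unit circle. Hence the theorem of Brown, Chevreau and Pearcy \cite{BCP}, on contractions whose spectrum contains the circle, does not apply. For an invertible contraction with compact defect we find a subspace invariant under both the operator and its inverse, whatever the spectrum is.

Like \cite{Sim,LS}, we start from Theorem \ref{Lom} and then solve an extremal problem. In \cite{LS} the problem is convex and the first variation suffices. Ours is not convex, and the information comes from the second variation. The idea of changing a pair of vectors by an amount comparable to the square root of an $L^1$-error is borrowed from the technique of S.~Brown \cite{Br}, although we produce the change in a different way.

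\section{Main results}

From now on $H$ is a complex Hilbert space with $\dim H>1$. The pairing $\la x,y\ra$ between $H$ and $H^*$ is bilinear. We write $A'$ for the transpose of $A$, acting in $H^*$, and $A^*$ for the Hilbert space adjoint. A subspace is {\it bi-invariant} for an invertible $T$ if it is invariant under $T$ and $T^{-1}$. The spaces $L^p$ and the Hardy spaces $H^p$ refer to the normalized Lebesgue measure $m$ on the unit circle $\T$; see \cite{Dur} for their standard properties.

Let $T$ be a completely non-unitary contraction. We need the following facts from \cite[Chapters II and III]{SNF}. For $u\in H^\infty$ the operators $u(\varrho T)$ converge strongly, as $\varrho\nearrow1$, to an operator $u(T)$ of norm at most $\|u\|_\infty$. If $u$ is outer, then $u(T)$ has dense range. The minimal unitary dilation of $T$ is absolutely continuous, so there are functions $g_{x,y}\in L^1$, depending bilinearly on $x\in H$ and $y\in H^*$, such that
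\begin{equation}\label{dil}
\|g_{x,y}\|_1\le\|x\|\,\|y\|,\qquad \la T^nx,y\ra=\int\zeta^ng_{x,y}\,dm\quad\text{for } n\ge0 .
\end{equation}
Suppose that $T$ is also invertible. We say that the pair $x,y$ {\it has a density} if there is $f\in L^1$ with
$$\la T^nx,y\ra=\int\zeta^nf\,dm\quad\text{for all } n\in\Z .$$
In this case we write $f=[x,y]$. By (\ref{dil}),
\begin{equation}\label{H1}
[x,y]-g_{x,y}\in H^1 .
\end{equation}

The following theorem is the core of the paper. It involves no compactness assumption, and it is proved in Section 3.

\begin{theorem}\label{corr}
Let $T$ be a completely non-unitary contraction with $\sigma(T)\subset\T$. If a pair $a\in H$, $b\in H^*$ has a density, then there are $x\in H$, $y\in H^*$ such that
$$\la T^nx,y\ra=0\ \text{ for all } n\in\Z,\qquad \|x-a\|^2+\|y-b\|^2\le9\,\|[a,b]\|_1 .$$
\end{theorem}

\begin{theorem}\label{contr}
An invertible contraction $T$ with compact $I-T^*T$ has a non-trivial bi-invariant subspace.
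\end{theorem}
\begin{proof}
Suppose that it has none. Then $H$ is infinite-dimensional, and the image of $T$ in the Calkin algebra is unitary. For $|\lambda|\ne1$ the operator $T-\lambda$ is Fredholm, and its kernel and range are bi-invariant. Hence it is invertible, and $\sigma(T)\subset\T$. The unitary part of $T$ reduces $T$, and a unitary operator has non-trivial reducing subspaces, so $T$ is completely non-unitary.

The operators $\rho(T)$, where $\rho$ is a trigonometric polynomial, form a commutative algebra, which is therefore not weakly dense. By Theorem \ref{Lom} there are non-zero $x_0,y_0$ with
$$|\la\rho(T)x_0,y_0\ra|\le\|\rho(T)\|_e\le\max_\T|\rho| .$$
Thus $\la T^nx_0,y_0\ra=\int\zeta^nd\mu$, $n\in\Z$, for a complex measure $\mu$. By (\ref{dil}) and the theorem of F.~and M.~Riesz, $\mu$ is absolutely continuous. So the pair has a density $f_0$. It is non-zero, because the vectors $T^nx_0$, $n\in\Z$, span $H$.

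Choose disjoint sets $E_1,E_2$ with $\int_{E_j}|f_0|\,dm=\frac12\|f_0\|_1$. Let trigonometric polynomials $\rho_j$ tend to $\chi_{E_j}\overline{f_0}/|f_0|$ in $L^2(|f_0|\,dm)$, $j=1,2$. The pair $\rho_1(T)x_0$, $\rho_2(T)'y_0$ has density $\rho_1\rho_2f_0$, which tends to $0$ in $L^1$. The norms of both vectors stay away from zero, since $\la\rho_j(T)x_0,y_0\ra\to\frac12\|f_0\|_1$. After normalization we get unit vectors $a,b$ with $\|[a,b]\|_1<1/9$.

The vectors $x,y$ given by Theorem \ref{corr} are then non-zero. The closed span of $\{T^nx:n\in\Z\}$ is a non-zero bi-invariant subspace annihilated by $y$, a contradiction.
\end{proof}

In Section 4 we deduce from this a statement which is stable under nuclear perturbations.

\begin{theorem}\label{nucl}
If $T$ is invertible, $I-T^*T$ is compact and $(I-T^*T)_-$ is nuclear, then $T$ has a non-trivial bi-invariant subspace.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
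Take $c>\|T\|$. The operator $W=(T-ic)(T+ic)^{-1}$ is invertible, and
\begin{equation}\label{cay}
I-W^*W=4c\,(T^*-ic)^{-1}(\im T)(T+ic)^{-1}.
\end{equation}
A selfadjoint operator has nuclear negative part if and only if it majorizes a selfadjoint nuclear operator. Hence Theorem \ref{nucl} applies to $W$, and $(T+ic)^{-1}=(I-W)/2ic$ has a non-trivial invariant subspace. The spectrum of $(T+ic)^{-1}$ lies in a closed disc that does not contain $0$. So $T+ic$ is a limit of polynomials in $(T+ic)^{-1}$, and the subspace is invariant under $T$.

Now take a chain that is maximal among chains of invariant subspaces of $T$. It is closed under intersections and closed spans. If $M_1\subset M_2$ are adjacent members, the compression of $T$ to $M_2\ominus M_1$ again has compact imaginary part with nuclear negative part. By maximality it has no non-trivial invariant subspace, so $\dim(M_2\ominus M_1)=1$. Therefore the chain is maximal among all chains of subspaces.
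\end{proof}

If $I-T^*T$ is compact, then $T$ has closed range. If moreover $T$ is non-zero and not invertible, its kernel or its range is a non-trivial invariant subspace. Together with Theorem \ref{contr} this gives:

\begin{corollary}
Every contraction $T$ with compact $I-T^*T$ has a non-trivial invariant subspace.
\end{corollary}

Bi-invariance also allows us to treat unbounded operators.

\begin{corollary}
Let $A$ be a selfadjoint operator, possibly unbounded, and let $V\ge0$ be a bounded operator such that $V(A-i)^{-1}$ is compact. Then the group $e^{it(A+iV)}$, $t\in\mathbb R$, has a non-trivial invariant subspace.
\end{corollary}
\begin{proof}
Put $T=A+iV$ and define $W$ as above, with $c>\|V\|$. Formula (\ref{cay}) holds with $V$ in place of $\im T$, so Theorem \ref{contr} applies to $W$. It gives a non-trivial subspace invariant under $(T+ic)^{-1}$ and $(T-ic)^{-1}$. By analytic continuation this subspace is invariant under $(T-\lambda)^{-1}$ whenever $|\im\lambda|>\|V\|$, and hence under the group.
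\end{proof}

\section{Proof of Theorem \ref{corr}}

We use Stegall's variational principle (\cite{St}; see also \cite[Chapter 5]{Ph}) in the following form.

\begin{quote}\it
Let $\mathcal C$ be a non-empty weakly compact convex subset of a real Banach space, and let $J:\mathcal C\to\mathbb R$ be bounded below and lower semicontinuous in norm. Then there are continuous linear functionals $\ell$ of arbitrarily small norm such that $J+\ell$ attains its minimum on $\mathcal C$.
\end{quote}

We also need two lemmas. The first is a variant of the classical Khinchin--Ostrowski theorem. In it, $T$ is as in Theorem \ref{corr}.

\begin{lemma}\label{closed}
Let $x_n\to x$ and $y_n\to y$ in norm. Suppose that the pairs $x_n,y_n$ have densities $f_n$ with $|f_n|\le t_n$, where the functions $t_n$ are bounded in $L^1$ and $t_n\to t$ a.e. Then the pair $x,y$ has a density, and $|[x,y]|\le t$.
\end{lemma}
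\begin{proof}
By Fatou's lemma $t\in L^1$. The functions $u_k=f_k/(1+t_k)$ are bounded by $1$. By weak compactness in $L^2$ and Mazur's theorem, there are finite convex combinations $\sum_{k\ge n}c_{nk}u_k$ which converge a.e.\ to a function $u$. Since $t_k\to t$ a.e., the functions $\tilde f_n=\sum_{k\ge n}c_{nk}f_k$ converge a.e.\ to $f=(1+t)u$, and $|f|\le t$.

By (\ref{dil}) and (\ref{H1}), $\tilde f_n=g_n+h_n$, where $g_n\to g_{x,y}$ in $L^1$ and $h_n\in H^1$. The functions $h_n$ are bounded in $L^1$ and converge a.e.\ to $h=f-g_{x,y}$, so they converge in $L^{1/2}$. Hence $h\in H^{1/2}\cap L^1=H^1$, and the Taylor coefficients of $h_n$ converge to those of $h$. Therefore, for each $j\in\Z$,
$$\int\zeta^jf\,dm=\lim_n\int\zeta^j\tilde f_n\,dm=\la T^jx,y\ra ,$$
as required.
\end{proof}

\begin{lemma}\label{powers}
Let $f\in L^1$, let $\theta$ be a measurable function with $|\theta|\le1$, and let $0<r<1$. Suppose that

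{\rm(a)} the $L^1$-distance from $\theta^nf$ to $H^1$ is $O(r^n)$;

{\rm(b)} at each fixed point of the open unit disc, the Poisson integral of $\theta^nf$ is $O(r^n)$.

\noindent Then $|\theta|<1$ a.e.\ on the set $\{f\ne0\}$.
\end{lemma}
\begin{proof}
Write $\theta^nf=h_n+e_n$ with $h_n\in H^1$ and $\|e_n\|_1=O(r^n)$. By (b),
\begin{equation}\label{decay}
h_n(w)=O(r^n)\quad\text{for each fixed } w,\ |w|<1 .
\end{equation}
Put $k_n=h_{n+1}h_{n-1}-h_n^2\in H^{1/2}$. Since $(\theta^{n+1}f)(\theta^{n-1}f)=(\theta^nf)^2$, the boundary function of $k_n$ is a sum of six products. In each of them one factor is bounded in $L^1$ and the other is $O(r^n)$ in $L^1$. By the Cauchy--Schwarz inequality and the monotonicity of integral means,
$$\int|k_n(\varrho\zeta)|^{1/2}dm(\zeta)\le Cr^{n/2}\quad\text{for all }\varrho<1 .$$
Fix positive $s,t$ with $r<s<t^2<1$. By Chebyshev's inequality, for every $\varrho<1$,
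\begin{equation}\label{cheb}
m\{\zeta:\ |k_n(\varrho\zeta)|>s^n\text{ for some }n>N\}\le C\sum_{n>N}(r/s)^{n/2}.
\end{equation}

Suppose that the set $E=\{|\theta|=1,\ |f|>2d\}$ has positive measure for some $d>0$. Since $e_n\to0$ in $L^1$, for all large $N$ the inequalities
\begin{equation}\label{start}
|h_N|>d,\qquad |h_{N+1}|>\tfrac{1+t}2\,|h_N|
\end{equation}
hold on a subset of $\T$ of measure greater than $m(E)/2$. Fix such an $N$ for which, in addition, the right side of (\ref{cheb}) is less than $m(E)/4$ and $d^{-2}\sum_{n>N}(s/t^2)^n<\frac{1-t}2$. Taking $\varrho$ close to $1$, we find a point $w=\varrho\zeta$ at which (\ref{start}) holds and $|k_n(w)|\le s^n$ for all $n>N$.

Put $a_n=h_n(w)$. We claim that $|a_{n+1}|\ge t|a_n|$ for $n\ge N$. For $n=N$ this follows from (\ref{start}). Suppose that it is true for the indices $N,\dots,n-1$. Then $|a_j|\ge dt^j$ for $N\le j\le n$, and so
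$$\Bigl|\frac{a_{j+1}}{a_j}-\frac{a_j}{a_{j-1}}\Bigr|=\frac{|k_j(w)|}{|a_ja_{j-1}|}\le d^{-2}(s/t^2)^j,\qquad N<j\le n .$$
Summing over $j$ we get $|a_{n+1}/a_n|\ge\frac{1+t}2-\frac{1-t}2=t$, which proves the claim. Thus $|h_n(w)|\ge dt^n$ for all $n\ge N$. Since $t>r$, this contradicts (\ref{decay}).
\end{proof}

We now prove the theorem. We may assume that $[a,b]\ne0$. Put $L=\frac94\|[a,b]\|_1$.

\medskip

{\bf Step 1. The extremal problem.} Consider the real Banach space $H\oplus H^*\oplus L^1_{\mathbb R}$. Call a triple $(x,y,v)$ admissible if $v\ge0$ and the pair $x,y$ has a density with $|[x,y]|\le e^v-1$. For admissible triples set
$$J(x,y,v)=\int(e^v-1+v)\,dm+\tfrac14\bigl(\|x-a\|^2+\|y-b\|^2\bigr),$$
and set $J=+\infty$ for all other triples. A sequence converging in $L^1$ has a subsequence converging a.e., so Lemma \ref{closed} and Fatou's lemma show that $J$ is lower semicontinuous. Since $v^2\le e^v-1$ for $v\ge0$, the set $\{J<L\}$ lies in the weakly compact convex set
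$$\mathcal C=\{(x,y,v):\ \|x-a\|^2+\|y-b\|^2\le4L,\ \|v\|_2^2\le L\}.$$
The value $J_0$ of $J$ at $(a,b,\log(1+|[a,b]|))$ is at most $2\|[a,b]\|_1<L$.

Apply Stegall's principle to $\min(J,L)$ on $\mathcal C$. The restriction of $\ell$ to $L^1_{\mathbb R}$ is given by a real function $\varphi\in L^\infty$. We take $\ell$ so small that $\|\varphi\|_\infty\le\frac12$ and $\sup_{\mathcal C}|\ell|<(L-J_0)/2$. Then the minimum point $(x,y,v)$ satisfies $J<L$, and it minimizes $J+\ell$ on the set $\{J<L\}$. In particular
$$\|x-a\|^2+\|y-b\|^2\le4L=9\|[a,b]\|_1 .$$
It remains to prove that the function $f=[x,y]$ is zero. {\it Suppose that $f\ne0$.}

Put $c=1+\varphi$, so that $\frac12\le c\le\frac32$. The expression $e^v-1+cv$ increases with $v$, hence $v=\log(1+|f|)$. For triples of this form, the part of $J+\ell$ that depends on $v$ equals
$$\int F(\zeta,|f(\zeta)|)\,dm,\qquad\text{where } F(\zeta,t)=t+c(\zeta)\log(1+t).$$
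The first two derivatives of $s\mapsto F(\zeta,e^s|f(\zeta)|)$ at $s=0$ are
$$F_1=|f|+\frac{c|f|}{1+|f|},\qquad F_2=|f|+\frac{c|f|}{(1+|f|)^2}.$$
We have $|f|\le F_2\le F_1\le\frac52|f|$, and $F_2<F_1$ wherever $f\ne0$. The logarithmic term was introduced to obtain this strict inequality.

\medskip

{\bf Step 2. The second variation.} Let $d\nu=|f|\,dm$. Denote by $\mathcal X$ the closure in $H\oplus L^2(\nu)$ of the set of pairs $(\rho(T)x,\rho)$, where $\rho$ is a trigonometric polynomial. The bilinear form
\begin{equation}\label{dual}
\bigl((\xi,p),(\eta,q)\bigr)\mapsto\la\xi,\eta\ra-\int pqf\,dm
\end{equation}
identifies $H^*\oplus L^2(\nu)$ with the dual of $H\oplus L^2(\nu)$. Let $\mathcal Y$ be the annihilator of $\mathcal X$ for this form. Then $\mathcal X$ is the annihilator of $\mathcal Y$, and we have $(x,1)\in\mathcal X$, $(y,1)\in\mathcal Y$.

The subspace $\mathcal X$ is invariant under the map $(\xi,p)\mapsto(u(T)\xi,up)$ if $u$ is a trigonometric polynomial. By approximation the same holds for $u\in H^\infty$. Consequently $\mathcal Y$ is invariant under $(\eta,q)\mapsto(u(T)'\eta,uq)$ for all these $u$. Taking $u=\zeta^n$ we see that
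\begin{equation}\label{prod}
[\xi,\eta]=pqf\quad\text{for }(\xi,p)\in\mathcal X,\ (\eta,q)\in\mathcal Y .
\end{equation}

Let $\mathcal Z=\mathcal X\oplus\mathcal Y$. For $z=((\xi,p),(\eta,q))\in\mathcal Z$ we write
$$\alpha=p-q,\qquad\beta=p+q ,$$
and we use the same letters, with the corresponding marks, for other elements of $\mathcal Z$. By (\ref{prod}), for real $\varepsilon$ the pair $x+\varepsilon\xi$, $y+\varepsilon\eta$ has density $f_\varepsilon=(1+\varepsilon p)(1+\varepsilon q)f$. We claim that
\begin{equation}\label{taylor}
\begin{split}
\int F(\zeta,|f_\varepsilon|)\,dm={}&\int F(\zeta,|f|)\,dm+\varepsilon\int F_1\re\beta\,dm\\
&+\frac{\varepsilon^2}2\int\bigl(F_2(\re\beta)^2-F_1\re(p^2+q^2)\bigr)\,dm+o(\varepsilon^2).
\end{split}
\end{equation}
The corresponding expansion of the integrand holds at each point where $f\neq0$, because
$$\log|f_\varepsilon/f|=\varepsilon\re\beta-\tfrac{\varepsilon^2}2\re(p^2+q^2)+o(\varepsilon^2).$$
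The function $w\mapsto F(\zeta,|wf(\zeta)|)$ on $\mathbb C$ has Lipschitz constant at most $C|f(\zeta)|$, and its second derivatives in the disc $|w-1|\le\frac12$ are at most $C|f(\zeta)|$, with an absolute constant $C$. Comparing its values at $1+\varepsilon\beta+\varepsilon^2pq$, at $1+\varepsilon\beta$ and at $1$, we get
$$\bigl|F(\zeta,|f_\varepsilon|)-F(\zeta,|f|)-\varepsilon F_1\re\beta\bigr|\le C_1\varepsilon^2(|pq|+|\beta|^2)|f| .$$
So (\ref{taylor}) follows by dominated convergence.

For small $\varepsilon$ the triple $(x+\varepsilon\xi,\,y+\varepsilon\eta,\,\log(1+|f_\varepsilon|))$ belongs to $\{J<L\}$. Hence the coefficient of $\varepsilon^2$ in the expansion of $J+\ell$ is non-negative:
$$\tfrac12\int\bigl(F_2(\re\beta)^2-F_1\re(p^2+q^2)\bigr)\,dm+\tfrac14\bigl(\|\xi\|^2+\|\eta\|^2\bigr)\ge0 .$$
Since $2(p^2+q^2)=\alpha^2+\beta^2$ and $2(\re\beta)^2=|\beta|^2+\re(\beta^2)$, this means that $\re B(z,z)\le N(z)^2$, where
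$$B(z,\tilde z)=\int\bigl(F_1\alpha\tilde\alpha+(F_1-F_2)\beta\tilde\beta\bigr)\,dm,\qquad
N(z)^2=\|\xi\|^2+\|\eta\|^2+\int F_2|\beta|^2dm .$$
Here $B$ is a symmetric bilinear form and $N$ is a Hilbertian seminorm on the complex space $\mathcal Z$. Multiplying $z$ by a unimodular constant we obtain $|B(z,z)|\le N(z)^2$. Polarization and the parallelogram law give $|B(z,\tilde z)|\le\frac12(N(z)^2+N(\tilde z)^2)$, and after scaling,
\begin{equation}\label{B}
|B(z,\tilde z)|\le N(z)N(\tilde z)\quad\text{for all } z,\tilde z\in\mathcal Z .
\end{equation}
Note that $B$ involves $\alpha$, while $N$ does not.

\medskip

{\bf Step 3. A multiplier that decreases $N$.} We show that there are $r\in(0,1)$ and a function $\theta$ with the following properties. First, $|\theta|\le1$ on $\T$, and $|\theta|=1$ on a subset of $\{f\neq0\}$ of positive measure. Second,
\begin{equation}\label{step}
\text{for each } z\in\mathcal Z\text{ there is } z^+\in\mathcal Z\text{ with }\ \alpha^+=\theta\alpha,\quad N(z^+)\le rN(z).
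\end{equation}

On the set $\{f\ne0\}$ put $\tau=F_2/f$ and $\omega=(F_1-F_2)/f$. These functions are bounded and have the same argument at each point. Moreover $|\tau|\ge1$ and $\omega\ne0$.

Let $z\in\mathcal Z$. By (\ref{B}) and the Riesz representation theorem, there are $\xi_*\in H$, $\eta_*\in H^*$ and $\beta_*\in L^2(\nu)$ such that
\begin{equation}\label{star}
\|\xi_*\|^2+\|\eta_*\|^2+\int F_2|\beta_*|^2dm\le N(z)^2
\end{equation}
and $B(z,\tilde z)=\la\tilde\xi,\eta_*\ra+\la\xi_*,\tilde\eta\ra+\int F_2\beta_*\tilde\beta\,dm$ for all $\tilde z\in\mathcal Z$. Put
$$\alpha^\sharp=(\tau+\omega)\alpha,\qquad\beta^\sharp=\tau\beta_*-\omega\beta .$$
Then the last identity becomes
$$\int(\alpha^\sharp\tilde\alpha-\beta^\sharp\tilde\beta)f\,dm=\la\tilde\xi,\eta_*\ra+\la\xi_*,\tilde\eta\ra .$$
For $\tilde z\in\mathcal X\oplus0$ we have $\tilde\alpha=\tilde\beta=\tilde p$, so by (\ref{dual}) it says that $(\eta_*,\alpha^\sharp-\beta^\sharp)\in\mathcal Y$. For $\tilde z\in0\oplus\mathcal Y$ we have $-\tilde\alpha=\tilde\beta=\tilde q$, and it says that $(\xi_*,-\alpha^\sharp-\beta^\sharp)\in\mathcal X$. Therefore
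$$z^\sharp=\tfrac12\bigl((-\xi_*,\ \beta^\sharp+\alpha^\sharp),\ (-\eta_*,\ \beta^\sharp-\alpha^\sharp)\bigr)$$
belongs to $\mathcal Z$, and the two functions attached to it are indeed $\alpha^\sharp$ and $\beta^\sharp$.

Choose a value $(\tau_0,\omega_0)$ of the function $(\tau,\omega)$ which lies in its essential range; almost every value does. Then $\omega_0\neq0$, and the number $\Lambda=|\tau_0+2\omega_0|$ equals $|\tau_0|+2|\omega_0|$. For $\delta\in(0,\frac14)$ the set
$$E=\{f\ne0,\ |\tau-\tau_0|<\delta,\ |\omega-\omega_0|<\delta\}$$
has positive measure. Let $u\in H^\infty$ be an outer function with $|u|=|\tau+\omega+\omega_0|^{-1}$ on $E$ and $|u|=\delta$ on $\T\setminus E$. Put $\theta=u\,(\tau+\omega+\omega_0)$ on $\{f\ne0\}$ and $\theta=0$ elsewhere. Then $|\theta|=1$ on $E$, and $|\theta|\le1$ on $\T$ if $\delta$ is small.

Let $z^+\in\mathcal Z$ be the result of applying $u$ to both components of $z^\sharp+\omega_0z$. Then $\alpha^+=\theta\alpha$, and
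$$(\xi^+,\eta^+,\beta^+)=\bigl(-\tfrac12u(T)\xi_*,\,-\tfrac12u(T)'\eta_*,\,u\tau\beta_*\bigr)+\bigl(\omega_0u(T)\xi,\ \omega_0u(T)'\eta,\ u(\omega_0-\omega)\beta\bigr).$$
By (\ref{star}) and the triangle inequality, $N(z^+)\le rN(z)$, where
$$r=\max\bigl\{\tfrac12\|u\|_\infty,\ \|u\tau\|_{L^\infty(\nu)}\bigr\}+\max\bigl\{|\omega_0|\,\|u\|_\infty,\ \|u(\omega_0-\omega)\|_{L^\infty(\nu)}\bigr\}.$$
As $\delta\to0$ we have $\|u\|_\infty\to1/\Lambda$, $\|u\tau\|_{L^\infty(\nu)}\to|\tau_0|/\Lambda$ and $\|u(\omega_0-\omega)\|_{L^\infty(\nu)}\to0$. Since $|\tau_0|\ge1$, it follows that
$$r\to\frac{|\tau_0|+|\omega_0|}{|\tau_0|+2|\omega_0|}<1 .$$
Neither $r$ nor $\theta$ depends on $z$. So (\ref{step}) holds if $\delta$ is small enough.

\medskip

{\bf Step 4. The contradiction.} Start with $z_0=((x,1),(0,0))$, for which $\alpha_0=1$, and apply (\ref{step}) repeatedly. We obtain $z_n\in\mathcal Z$ with $\alpha_n=\theta^n$ and $N(z_n)=O(r^n)$. Since $\alpha_n=2p_n-\beta_n$, formula (\ref{prod}) gives
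$$\theta^nf=2[\xi_n,y]-\beta_nf .$$
Here $\|\xi_n\|\le N(z_n)$ and $\|\beta_nf\|_1\le\|f\|_1^{1/2}N(z_n)$, so both are $O(r^n)$.

By (\ref{dil}) and (\ref{H1}), the distance from $[\xi_n,y]$ to $H^1$ is at most $\|\xi_n\|\,\|y\|$. So condition (a) of Lemma \ref{powers} holds. The Poisson integral of $[\xi_n,y]$ at a point $w$ has modulus at most
$$\|\xi_n\|\,\|y\|\sum_{k\in\Z}|w|^{|k|}\|T^k\| ,$$
and the series converges because $\sigma(T)\subset\T$. So (b) holds as well. The lemma says that $|\theta|<1$ a.e.\ on $\{f\ne0\}$, whereas $|\theta|=1$ on $E$. This contradiction shows that $f=0$. $~~\blacksquare$

\section{Proof of Theorem \ref{nucl}}

We show that either $T$ is a contraction in a stronger norm on a smaller space, or its powers grow slowly in both directions. In the second case we use Wermer's theorem (\cite{Wer}; see also \cite[Chapter 5]{CF}):

\begin{quote}\it
If $T$ is invertible, $\|T^n\|=O(\exp|n|^s)$, $n\in\Z$, for some $s<1$, and $\sigma(T)$ has more than one point, then $T$ has a non-trivial bi-invariant subspace.
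\end{quote}

Suppose that $T$ has no non-trivial bi-invariant subspace. As in the proof of Theorem \ref{contr}, $H$ is infinite-dimensional and $\sigma(T)\subset\T$. Put $K=I-T^*T$. We have $K_+\ne0$, since otherwise Theorem \ref{contr} applies to $T^{-1}$. Set
$$D=K_-^{1/2},\qquad S=(I+D^2)^{1/2},\qquad T_0=TS^{-2}.$$
Then $D$ is a Hilbert--Schmidt operator and $T=T_0+T_0D^2$. Since $T^*T\le S^2$, we have $\|T_0S\|\le1$. Hence
\begin{equation}\label{defects}
S^{-2}D^2\le I-T_0^*T_0,\qquad T_0D^2T_0^*\le I-T_0T_0^* .
\end{equation}
On the unitary part of the contraction $T_0$ we have $D=0$ and $T=T_0$. This part is bi-invariant for $T$, and $T$ is not unitary, so $T_0$ is completely non-unitary.

\medskip

{\bf Step 1. A determinant.} This step follows the standard use of characteristic functions and their scalar multiples \cite{SNF}. For $|z|<1$ put
$$R(z)=(I-zT)^{-1},\qquad R_0(z)=(I-zT_0)^{-1},\qquad\Phi(z)=S^{-1}\bigl(I-zDR_0(z)T_0D\bigr).$$
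The resolvent identity gives
\begin{equation}\label{res}
R(z)-R_0(z)=zR_0(z)T_0D^2R(z),\qquad\Phi(z)DR(z)=S^{-1}DR_0(z).
\end{equation}
The operator $\Phi(z)$ is invertible, because $I-zR_0(z)T_0D^2=R_0(z)(I-zT)$ is.

It is also a contraction. Indeed, for $v\in H$ let $h=zR_0(z)T_0Dv$. Then $h=zT_0(h+Dv)$, so $\|h\|\le\|S^{-1}(h+Dv)\|$. Since $\Phi(z)v=S^{-1}(v-Dh)$, the identity
$$\|S^{-1}(h+Dv)\|^2+\|S^{-1}(v-Dh)\|^2=\|h\|^2+\|v\|^2$$
shows that $\|\Phi(z)v\|\le\|v\|$.

The function $I-\Phi(z)$ is analytic with values in the nuclear operators. So $\Delta(z)=\det\Phi(z)$ is analytic and has no zeros. Its modulus is the product of the singular numbers of the contraction $\Phi(z)$, whence $|\Delta|\le1$ and $\|\Phi(z)^{-1}\|\le1/|\Delta(z)|$.

By (\ref{defects}), the vector functions $S^{-1}DR_0(z)x$ and $(R_0(z)T_0D)'y$ are of class $H^2$, with norms at most $\|x\|$ and $\|y\|$. Put
$$v_x(z)=DR(z)x,\qquad G_{x,y}(z)=\la(R(z)-R_0(z))x,y\ra .$$
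It follows from (\ref{res}) that
\begin{equation}\label{Hp}
\|\Delta v_x\|_{H^2}\le\|x\|,\qquad\|\Delta G_{x,y}\|_{H^1}\le\|x\|\,\|y\| .
\end{equation}
In particular $v_x$ and $G_{x,y}$ have boundary values a.e.

\medskip

{\bf Step 2. A functional calculus.} Let $\gamma$ be an outer function with $|\gamma(\bar\zeta)|=|\Delta(\zeta)|$ a.e. Consider functions $\psi\in\gamma L^\infty$ whose analytic part $\psi_+=\sum_{n\ge0}\hat\psi(n)\zeta^n$ is bounded. By (\ref{Hp}), the formula
$$\la\Gamma(\psi)x,y\ra=\la\psi_+(T_0)x,y\ra+\int\psi(\bar\zeta)G_{x,y}(\zeta)\,dm$$
defines an operator $\Gamma(\psi)$ of norm at most $\|\psi_+\|_\infty+\|\psi/\gamma\|_\infty$. Since $DR_0(z)x$ is of class $H^2$,
\begin{equation}\label{DR0}
\int\psi(\bar\zeta)\,(DR_0x)(\zeta)\,dm=D\psi_+(T_0)x .
\end{equation}
From $R=I+zTR$ and $R_0=I+zT_0R_0$ we get
$$G_{x,y}(z)=zG_{x,T'y}(z)+z\la T_0D^2R_0(z)x,y\ra .$$
Multiply the boundary values by $\bar\zeta\psi(\bar\zeta)$ and integrate. Using (\ref{DR0}) and $(\zeta\psi)_+=\zeta\psi_++\hat\psi(-1)$, we obtain
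\begin{equation}\label{shift}
\Gamma(\zeta\psi)=T\,\Gamma(\psi)+\hat\psi(-1)I .
\end{equation}
Next, $G_{x,D'y}=\la v_x-DR_0x,y\ra$, so (\ref{DR0}) also gives $D\Gamma(\psi)x=\int\psi(\bar\zeta)v_x(\zeta)\,dm$.

Put $\Gamma=\Gamma(\gamma)$. By (\ref{shift}), $T^n\Gamma=\Gamma(\zeta^n\gamma)$ for $n\ge0$. Thus the vectors $DT^n\Gamma x$ are Fourier coefficients of $\gamma(\bar\zeta)v_x(\zeta)$, and by (\ref{Hp}),
\begin{equation}\label{bessel}
\sum_{n\ge0}\|DT^n\Gamma x\|^2\le\|x\|^2 .
\end{equation}

\medskip

{\bf Step 3. The two cases.} Let $\mathcal H$ be the set of $x\in H$ for which
$$|x|^2:=\|x\|^2+\sum_{n\ge0}\|DT^nx\|^2<\infty .$$
With this norm $\mathcal H$ is a Hilbert space, on which $T$ and $T^{-1}$ act boundedly. By (\ref{bessel}), $\Gamma$ is a bounded operator from $H$ to $\mathcal H$.

Suppose first that $\mathcal H\ne0$. Then $\mathcal H$ is infinite-dimensional, since otherwise it would be a non-trivial bi-invariant subspace. Let $T_1$ be the operator $T$ acting in $\mathcal H$. We have
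$$|x|^2-|Tx|^2=\|K_+^{1/2}x\|^2 ,$$
so $T_1$ is an invertible contraction with compact $I-T_1^*T_1$. Its unitary part lies in $\bigcap_{n\in\Z}\ker(K_+T^n)$, which is a proper bi-invariant subspace of $H$ and hence is zero. So $T_1$ is completely non-unitary.

For $x\in\mathcal H$ the function $v_x$ is of class $H^2$. Hence $G_{x,y}\in H^1$, with Taylor coefficients $\la(T^n-T_0^n)x,y\ra$, and
$$\la\Gamma x,y\ra=\lim_{\varrho\nearrow1}\la\gamma(\varrho T)x,y\ra .$$
Thus $\Gamma$ coincides on $\mathcal H$ with $\gamma(T_1)$, whose range is dense in $\mathcal H$ because $\gamma$ is outer. By Theorem \ref{contr}, $T_1$ has a non-trivial bi-invariant subspace $M\subset\mathcal H$. It is invariant under $\gamma(T_1)$, so it lies in $\Gamma^{-1}(M)$, which is a proper closed subspace of $H$. The closure of $M$ in $H$ is therefore a non-trivial bi-invariant subspace of $T$, a contradiction.

Suppose now that $\mathcal H=0$, so that $\Gamma=0$. For $|w|<1$ take $\psi=\gamma/(\zeta-w)$. Then $\psi_+=(\gamma-\gamma(w))/(\zeta-w)$, $\hat\psi(-1)=\gamma(w)$ and $\zeta\psi=\gamma+w\psi$. So (\ref{shift}) becomes $(T-w)\Gamma(\psi)=-\gamma(w)I$. From this and from (\ref{res}) we get
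$$\|(T-w)^{-1}\|\le\frac3{(1-|w|)\,|\gamma(w)|},\qquad\|(I-wT)^{-1}\|\le\frac C{(1-|w|)^2\,|\Delta(w)|}.$$
The functions $\gamma$ and $\Delta$ are bounded and have no zeros. By Harnack's inequality both norms are at most $\exp(C_1/(1-|w|))$. Cauchy's estimates on the circles $|w|=1-\frac12|n|^{-1/2}$ now give $\|T^n\|\le\exp(C_2|n|^{1/2})$ for all $n\in\Z$.

By Wermer's theorem $\sigma(T)$ is a single point $\lambda$. The image of $T-\lambda$ in the Calkin algebra is then normal and quasinilpotent, so $T-\lambda$ is compact. It is non-zero, and by Lomonosov's theorem \cite{Lom73} a non-zero compact operator has a non-trivial subspace invariant under every operator commuting with it. This subspace is bi-invariant for $T$, which is the final contradiction. $~~\blacksquare$

\end{document}
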